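\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,booktabs,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Spread}{\mathsf{Spread}}
\DeclareMathOperator{\Var}{Var}

\title{Critical first-passage percolation beyond the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
First-passage percolation on $\Z^d$ is critical when each edge has weight zero with probability $p_c$. The growth of the passage time $T_n$ from the origin to distance $n$ is understood when $d=2$. When $d\geq3$, its order has been unknown even for weights in $\{0,1\}$, where the best upper bound was $\exp(C\sqrt{\log n})$.

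This paper solves the problem in high dimensions: for the nearest-neighbor lattice with $d\geq11$, and for sufficiently spread-out lattices with $d\geq7$. For every critical weight distribution $F$, the sequence $T_n$ is bounded if and only if $\sum_jF^{-1}(p_c+e^{-2^j})<\infty$, and we find its exact asymptotics when it is unbounded. For weights in $\{0,1\}$, we have $T_n=\log\log n/\log\lambda+O(1)$ a.s., where $\lambda=3/2$ if $d=7$ and $\lambda=2$ if $d\geq8$.

We also prove that the planar upper bound holds in every dimension. In particular, $T_n=O(\log n)$ a.s., and $T_n$ is bounded whenever $\sum_kF^{-1}(p_c+e^{-k})<\infty$. Parts of the proofs resemble Calvert's method of approximating a process more and more accurately as it grows.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How much does it cost to leave a large box, if the edges that cost nothing form a critical percolation configuration? With fewer free edges, the cost is proportional to the radius $n$ of the box \cite{Kes86}. With more, it is bounded, because a path can reach the infinite free cluster and stay there. At the critical point, a path must pay to move from one finite cluster to the next. The total depends on how quickly it finds larger clusters, and on how cheaply it can enter them.

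The answer is known in the plane and on trees, but it has remained open on $\Z^d$ for $d\geq3$ (Table~\ref{tab}). This paper gives the answer in high dimensions and proves a logarithmic upper bound in all dimensions.

\begin{table}[ht]
\centering
\caption{The critical passage time to distance $n$, for weights in $\{0,1\}$.}
\label{tab}
\begin{tabular}{lll}
\toprule
\textbf{Graph}&\textbf{Passage time}&\textbf{Reference}\\
\midrule
$\Z^2$&of order $\log n$&\cite{CCD}\\
Regular tree&$\log\log n/\log2+O(1)$&\cite{Bra}\\
$\Z^d$, $d\geq3$&at most $n^{o(1)}$&\cite{Cha}\\
$\Z^d$, $d\geq3$&at most $\exp(C\sqrt{\log n})$&stated in \cite{Kes93}\\
\midrule
$\Z^d$, $d\geq3$&at most $C\log n$&Theorems~\ref{thm all} and \ref{thm poisson}\\
$\Z^d$, high dimensions&$\log\log n/\log\min\{2,\frac{d-4}{2}\}+O(1)$&Theorem~\ref{thm main}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Notation}
{\em The lattice}. Let $d\geq2$. We give $\Z^d$ either its nearest-neighbor edges, in which case we put $L=1$, or the spread-out edges $\{x,y\}$ with $0<|x-y|\leq L$. Here $|\cdot|$ is the supremum norm. We write $\Delta$ for the degree, $\br{x}=\max\{|x|,1\}$, and $\Lambda_r=\{x:|x|\leq r\}$ for real $r\geq0$. An edge {\em touches} a set $S$ if it has an endpoint in $S$. The set $\partial S$ consists of the edges with exactly one endpoint in $S$, and the other endpoint of such an edge is its {\em outer endpoint}.

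{\em Percolation}. We write $p_c\in(0,\frac12]$ for the critical probability of bond percolation, and $A\conn B$ if an open path joins $A$ to $B$. The open cluster of $x$ is $\Cl(x)$. For $x\in\Lambda_r$, the set of vertices joined to $x$ by open paths inside $\Lambda_r$ is $\Cl_r(x)$. Percolation is critical unless we write $\P_p$, and $\tau(x,y)=\P(x\conn y)$. Constants $c,C>0$ depend only on the lattice and may change from line to line.

\subsection{Critical first-passage percolation}

Let $F$ be the distribution function of a law on $[0,\infty)$ with $F(0)=p_c$. We make no moment assumption. Give the edges independent {\em labels} $U_e$, uniform on $(0,1)$, and {\em weights} $F^{-1}(U_e)$, where $F^{-1}(u)=\inf\{t\geq0:F(t)\geq u\}$. The {\em passage time} $T(A,B)$ is the infimum of the total weights of the paths from $A$ to $B$. We study
\[
T_n:=T(0,\Lambda_n^c)\qquad\text{and}\qquad T_\infty:=\lim_{n\to\infty}T_n.
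\]
An edge has weight zero exactly when $U_e\leq p_c$, and we then call it {\em open}. We call it {\em $\delta$-cheap} if $U_e\leq p_c+\delta$. For $\delta\in(0,\frac12)$, a $\delta$-cheap edge has weight at most
\[
w(\delta):=F^{-1}(p_c+\delta).
\]
The function $w$ is positive, finite, and nondecreasing. The weights are {\em Bernoulli} if they belong to $\{0,1\}$, in which case $w\equiv1$.

In the plane, Chayes, Chayes, and Durrett \cite{CCD} proved that the mean Bernoulli passage time has order $\log n$, and Kesten and Zhang \cite{KZ} proved a central limit theorem. Zhang \cite{Zha} found that $T_\infty$ is finite for some critical $F$ and infinite for others. Damron, Lam, and Wang \cite{DLW} located the threshold: when $d=2$,
\begin{equation}\label{eq dlw}
T_\infty<\infty\ \text{a.s.}\quad\iff\quad\sum_{k\geq1}w(e^{-k})<\infty.
\end{equation}
Under a moment assumption, they also showed that $\E T_n$ has the order of the sum over $k\leq\log n$. These arguments use planar duality and circuits.

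For $d\geq3$, Chayes \cite{Cha} proved that Bernoulli passage times grow more slowly than any power of $n$, and Kesten \cite{Kes93} remarked that the argument extends to give $\exp(C\sqrt{\log n})$. To our knowledge, neither the order of growth nor an analogue of \eqref{eq dlw} has been known for any $d\geq3$; see \cite[Section 3.7]{ADH} for a survey. Bramson \cite{Bra} solved the corresponding problem for branching random walk, and random graphs are studied in \cite{BDH}.

\subsection{Statement of the main results}

We call the lattice {\em high-dimensional} if it is nearest-neighbor with $d\geq11$, or spread-out with $d\geq7$ and $L$ sufficiently large. In this case, for $n\geq3$, we define
\[
\lambda:=\min\Big\{2,\frac{d-4}{2}\Big\},\qquad J(n):=\frac{\log\log n}{\log\lambda},\qquad\Phi(n):=\sum_{1\leq j\leq J(n)}w\big(e^{-\lambda^j}\big).
\]

\begin{theorem}[Passage times in high dimensions]\label{thm main}
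Suppose that the lattice is high-dimensional.
\begin{enumerate}
\item[(a)] If $\sum_{j\geq1}w(e^{-2^j})<\infty$, then $T_\infty<\infty$ a.s.
\item[(b)] If $\sum_{j\geq1}w(e^{-2^j})=\infty$, then $T_\infty=\infty$ and $T_n/\Phi(n)\to1$ a.s.
\item[(c)] If the weights are Bernoulli, then $\sup_{n\geq3}|T_n-J(n)|<\infty$ a.s.
\end{enumerate}
\end{theorem}

For example, if $F(t)=p_c+e^{-1/t}$ for small $t>0$, then $T_\infty$ is infinite in the plane and finite in high dimensions. For $d\geq8$, the asymptotics have the form that Bramson found on trees. For $d=7$, the criterion is the same but the constant differs.

The following heuristic explains $\lambda$. A cluster of diameter $r$ has about $r^4$ vertices. It offers only about $r^{\min\{4,d-4\}}$ separate chances to enter a much larger cluster, because nearby vertices tend to find the same one. Each chance leads to distance $R$ with probability about $R^{-2}$. One closed edge should therefore take a path from scale $r$ to scale $r^\lambda$.

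The next two theorems make this precise. Let $B_j$ be the set of vertices that a path from the origin can reach using at most $j$ closed edges.

\begin{theorem}[Confinement]\label{thm confine}
If the lattice is high-dimensional, then a.s.\ there is $K<\infty$ such that $B_j\subseteq\Lambda_{\exp(K\lambda^j)}$ for every $j\geq0$.
\end{theorem}

This rate is attained even if the $j$th closed edge of the path is required to be very cheap.

\begin{theorem}[Doubly exponential growth]\label{thm growth}
Let $\delta_j=\exp(-\lambda^j/j^2)$. If the lattice is high-dimensional, then a.s.\ there are finite $K$ and $j_0$ such that, for every integer $J\geq j_0$, we have $\delta_J<\frac12$ and
\[
\Big|\Big\{x:T(0,x)\leq K+\sum_{j_0\leq j<J}w(\delta_j)\Big\}\Big|\geq\exp(\lambda^J).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $a(u)=w(e^{-\lambda^u})$ for $u\geq0$. This function is bounded and nonincreasing. By the integral test, $\sum_ja(j)$ converges if and only if $\sum_jw(e^{-2^j})$ does. In this proof, $O(1)$ denotes a random quantity that is a.s.\ bounded in $n$.

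Since $\br{x}^{-d-1}$ is summable, the Borel--Cantelli lemma gives a random $\kappa>0$ such that $U_e\geq p_c+\kappa\br{x}^{-d-1}$ whenever $x$ is an endpoint of a closed edge $e$. By Theorem~\ref{thm confine}, there is then a random integer $k\geq1$ such that, for every $j\geq0$, we have $B_j\subseteq\Lambda_{\exp(\lambda^{j+k})}$, and every closed edge touching $B_j$ has weight at least $a(j+k)$.

If $j+k\leq J(n)$, then $B_j\subseteq\Lambda_n$. Every path from $0$ to $\Lambda_n^c$ then has a $(j+1)$st closed edge, and this edge touches $B_j$. Hence
\begin{equation}\label{eq lower}
T_n\geq\sum_{k\leq i\leq J(n)}a(i)\geq\Phi(n)-O(1).
\end{equation}

In the other direction, $|\Lambda_n|\leq n^{2d}<\exp(\lambda^J)$ once $J>J(n)+\log(2d)/\log\lambda$. Theorem~\ref{thm growth} therefore gives
\begin{equation}\label{eq upper}
T_n\leq\sum_{j_0\leq j\leq J(n)}w(\delta_j)+O(1).
\end{equation}
When $w\equiv1$, these two bounds prove (c).

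In general, fix $\eps\in(0,1)$. For large $j$, we have $w(\delta_j)\leq a((1-\eps)j)$. Moreover,
\[
\sum_{1\leq j\leq J(n)}a((1-\eps)j)\leq\frac1{1-\eps}\int_0^{J(n)}a(u)\,du\leq\frac{a(0)+\Phi(n)}{1-\eps}.
\]
Thus \eqref{eq upper} implies that $T_n\leq\Phi(n)/(1-\eps)+O(1)$. Together with \eqref{eq lower}, this proves (a) and (b).
\end{proof}

Our remaining results need no assumption on the dimension. The first shows that the condition in \eqref{eq dlw} is always sufficient.

\begin{theorem}[The planar bound in every dimension]\label{thm all}
For every $d\geq2$, there is $C$ such that, for every critical $F$,
\[
\sup_{n\geq3}\Big(T_n-C\sum_{1\leq k\leq\log n}w(e^{-k})\Big)<\infty\quad\text{a.s.}
\]
In particular, $T_n=O(\log n)$ a.s., and $T_\infty<\infty$ a.s.\ if $\sum_kw(e^{-k})<\infty$.
\end{theorem}

For instance, if the positive weights are uniform on $(0,1)$, then $T_\infty$ is finite on $\Z^3$. For Bernoulli weights, a refinement of one step of the proof gives an inequality that holds on all graphs.

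\begin{theorem}[Poisson domination]\label{thm poisson}
Give the edges of a countable graph independent weights in $\{0,1\}$. Let $A$ and $B$ be sets of vertices with $q:=\P(T(A,B)=0)>0$. Then $T(A,B)$ is stochastically dominated by a Poisson random variable with mean $\log(1/q)$.
\end{theorem}

The bound is attained in the limit by a long path whose edges are rarely closed. A related inequality of Grimmett and Piza \cite{GP} applies to all increasing events, but compares two different values of $p$.

\begin{corollary}\label{cor log}
For critical Bernoulli weights and every $d\geq2$,
\[
\E T_n\leq(d-1)\log n+C\qquad\text{and}\qquad\E T(0,x)\leq2d(d-1)\log\br{x}+C.
\]
\end{corollary}

We do not determine the order of $T_n$ when $3\leq d\leq6$, or on the nearest-neighbor lattice when $7\leq d\leq10$. We expect logarithmic growth for Bernoulli weights when $d\leq5$. By Theorem~\ref{thm poisson}, a proof that $\E T_n\geq c\log n$ would also show that $\P(0\conn\Lambda_n^c)$ decays polynomially.

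\subsection{Organization}
Section~\ref{sec prelim} lists the facts about percolation that we cite and uses them to describe large critical clusters. Section~\ref{sec ideas} presents the two ideas behind our upper bounds, with the estimates that implement them. Sections~\ref{sec confine} and \ref{sec growth} prove Theorems~\ref{thm confine} and \ref{thm growth}. Section~\ref{sec all} proves Theorem~\ref{thm all}, and Section~\ref{sec poisson} proves Theorem~\ref{thm poisson} and its corollary.

\section{Preliminaries}\label{sec prelim}

\subsection{Inputs from percolation}

We use the Harris--FKG and BK inequalities \cite{Gri}. In every dimension, the finite-size criterion for subcriticality (see \cite{DT}) gives
\begin{equation}\label{eq shell}
\sum_{n-L<|y|\leq n}\tau(0,y)\geq\frac1\Delta\qquad\text{for every integer $n\geq0$}.
\end{equation}
In particular, $\E|\Cl(0)|=\infty$. The tree-graph inequality \cite{AN} bounds the probability that $x_1,x_2,x_3,x_4$ belong to one cluster by the sum, over the three ways of splitting these points into two pairs, of the expression
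\begin{equation}\label{eq tree}
\sum_{u,v}\tau(x_1,u)\tau(x_2,u)\tau(u,v)\tau(v,x_3)\tau(v,x_4),
\end{equation}
written here for the pairs $\{x_1,x_2\}$ and $\{x_3,x_4\}$.

On a high-dimensional lattice, the following estimates hold for all $r,s\geq1$ and $p\in[p_c/2,p_c]$:
\begin{gather}
c\br{x-y}^{2-d}\leq\tau(x,y)\leq C\br{x-y}^{2-d},\label{eq tau}\\
\P(|\Cl(0)|\geq s)\leq Cs^{-1/2},\label{eq vol}\\
\P_p(0\conn\Lambda_r^c)\leq Cr^{-2}\exp\big(-c(p_c-p)^{1/2}r\big),\label{eq arm}\\
\P(|\Cl(0)\cap\Lambda_r|\geq sr^4)\leq Cr^de^{-cs}.\label{eq sparse}
\end{gather}
For \eqref{eq tau}, see \cite{HHS,Har,FH}. For \eqref{eq vol}, see \cite{BA,HS,FH}. The bound \eqref{eq arm} is proved in \cite{KN} for $p=p_c$ and in \cite{HMS,CHS} in general. The bound \eqref{eq sparse} is due to Aizenman \cite{Aiz}; see also \cite[Section 4]{KN}. Since $d>6$, standard convolution estimates and \eqref{eq tau} give
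\begin{equation}\label{eq conv}
\sum_u\tau(x,u)\tau(u,y)\leq C\br{x-y}^{4-d},\qquad\sum_{u,v}\tau(x,u)\tau(u,v)\tau(v,y)\leq C\br{x-y}^{6-d}.
\end{equation}

\subsection{Regular scales}

Assume in this subsection that the lattice is high-dimensional. The {\em energy} of a finite, nonempty set $A$ is
\[
\En(A):=\frac1{|A|^2}\sum_{x,y\in A}\br{x-y}^{4-d}.
\]
It is small when most pairs of points of $A$ are far apart, and it is always at least $1/|A|$.

\begin{definition}[Regular scale]
A number $r\geq3$ is regular if every $x\in\Lambda_{r/2}$ with $x\conn\Lambda_r^c$ satisfies
\[
|\Cl_r(x)|\geq r^4(\log r)^{-8}\qquad\text{and}\qquad\En(\Cl_r(x))\leq r^{-2\lambda}(\log r)^{12}.
\]
\end{definition}

\begin{lemma}\label{lem regular}
The probability that $r$ is not regular is at most $C\exp(-c(\log r)^2)$.
\end{lemma}

Sharper lower-tail estimates for the volume appear in \cite{CHS}. We give a short derivation of the bound that we need.

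\begin{proof}
We may assume that $r$ is large. Let $v=r^4(\log r)^{-8}$ and $p=p_c-v^{-1/2}$. For $x\in\Lambda_{r/2}$, let $E$ be the event that $x\conn\Lambda_r^c$ and $|\Cl_r(x)|\leq v$.

Explore the edges touching $\Cl_r(x)$ one at a time, stopping if more than $v$ vertices of $\Cl_r(x)$ are found. This decides $E$ using at most $m=\lceil\Delta(v+1)\rceil$ edges. If we pad their states with independent bits, then $E$ becomes an event about $m$ i.i.d.\ bits. The likelihood ratio of these bits under $\P_{p_c}$ with respect to $\P_p$ has second moment $(1+\frac{1}{vp(1-p)})^m\leq C$ under $\P_p$. By the Cauchy--Schwarz inequality and \eqref{eq arm},
\[
\P(E)\leq C\,\P_p(E)^{1/2}\leq C\exp(-cv^{-1/4}r)=C\exp(-c(\log r)^2).
\]
A union bound over $x$ handles the first condition.

By \eqref{eq sparse} and another union bound, except with probability $C\exp(-c(\log r)^2)$, we have $|\Cl(y)\cap(y+\Lambda_s)|\leq s^4(\log r)^2$ for every $y\in\Lambda_r$ and every power of two $s\in[1,4r]$. In this case, each $y\in\Cl_r(x)$ satisfies
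\[
\sum_{z\in\Cl_r(x)}\br{y-z}^{4-d}\leq C(\log r)^2\sum_ss^{8-d}\leq C(\log r)^3r^{4-2\lambda},
\]
because $4-2\lambda=\max\{8-d,0\}$. Averaging over $y$ and dividing by $|\Cl_r(x)|\geq v$ gives the second condition.
\end{proof}

\section{Proof ideas}\label{sec ideas}

Our strategy resembles that of Calvert's study of critical numerosity \cite{Cal}, which builds on \cite{CalHAT}. To show that a randomly rearranged set flies apart, he combines two ideas. The first is to make progress with a probability that does not depend on how the set is laid out. The second is to compare the process with a simpler one, in which clusters live in separate copies of $\Z^d$. The comparison fails with some probability at each step, but these probabilities are summable as long as the clusters separate quickly. We adapt his use of separate copies in Proposition~\ref{prop step}, though the estimates that it requires here are different.

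\subsection{Idea \#1: Progress regardless of the explored set}\label{sec idea1}

In this subsection, $d\geq2$ is arbitrary, $p=p_c$, and we assume that all open clusters are a.s.\ finite. A {\em state} is a pair $(S,D)$, where $S$ is a finite, nonempty set of reached vertices and $D$ is a finite set of revealed edges. Fix an ordering of the edges.

\begin{definition}[Round]
For $\delta\in(0,1-p]$, a $\delta$-round updates a state $(S,D)$ in two phases.
\begin{enumerate}
\item[(i)] While $\partial S\setminus D$ is nonempty, reveal the label of its first edge and add this edge to $D$. If the edge is open, add its outer endpoint to $S$.
\item[(ii)] Add to $S$ the endpoints of all $\delta$-cheap edges that were revealed in phase (i).
\end{enumerate}
\end{definition}

Phase (i) terminates because clusters are finite. If $\delta<\frac12$, then a round increases $\max_{x\in S}T(0,x)$ by at most $w(\delta)$.

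We measure progress by the chance of reaching a sparse target. Let $\Gamma$ contain each vertex with probability $h\in(0,1)$, independently of the other vertices and of the labels. Let $\eta_\delta$ be the set of $\delta$-cheap edges. For a deterministic state, let $f_{S,D}$ be the indicator that an open path with no edge in $D$ joins $S$ to $\Gamma$. Define
\[
M:=\P(0\conn\Gamma),\qquad\Psi(S,D):=\E f_{S,D},\qquad Q_\delta(S,D):=\E[f_{S,D}\mid\eta_\delta].
\]
Thus $Q_\delta(S,D)$ is the probability that $S$ is joined to $\Gamma$ when each edge of $\eta_\delta\setminus D$ is kept with probability $p/(p+\delta)$. When the state is random, we substitute it into these functions. The set $\Gamma$ is never revealed. By a union bound,
\begin{equation}\label{eq psi vol}
\Psi(S,D)\leq M|S|.
\end{equation}

During phase (i), $Q_\delta$ is a martingale, so it has a fair chance to double before the exploration dies out. Phase (ii) then recovers the largest value that it attained.

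\begin{lemma}\label{lem round}
Let $(S',D')$ result from a $\delta$-round from a deterministic state $(S,D)$. Write $Q=Q_\delta(S,D)$ and $Q'=Q_\delta(S',D')$. Then $Q'\geq Q$, and
\begin{equation}\label{eq round}
\P\big(Q'\geq2Q\ \text{ or }\ h|S'|\geq Q/2\bigm|\eta_\delta\big)\geq p/4.
\end{equation}
The same bound holds if we also condition on sets $\eta_{\delta'}$ with $\delta'\geq\delta$.
\end{lemma}

\begin{proof}
Under either conditioning, the edges of $\eta_\delta$ are independently open with probability $p/(p+\delta)\geq p$, and all other edges are closed. Let $(S_u,D_u)$ be the state after $u$ steps of phase (i), and let $Q_u=Q_\delta(S_u,D_u)$.

We first show that $Q'\geq Q_u$ for every $u$. Take a path in $\eta_\delta\setminus D_u$ from $S_u$ to $\Gamma$, and consider the part that follows its last visit to $S'$. Each edge of this part has an endpoint outside $S'$, whereas each edge of $\eta_\delta\cap(D'\setminus D_u)$ has both endpoints in $S'$. This part therefore avoids $D'$, which proves the claim.

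The sequence $(Q_u)$ is a bounded martingale, and $Q_0=Q>0$. Revealing a closed edge cannot increase it, and revealing an open edge multiplies it by at most $1/p$. Stop it when it first reaches $[2Q,\infty)$ or when phase (i) ends. The stopped value is at most $2Q/p$.

If the event in \eqref{eq round} fails, then we stop at the end of phase (i). At that time $\partial S_u\subseteq D_u$, so $Q_u\leq h|S_u|<Q/2$. If $\pi$ denotes the probability in \eqref{eq round}, then optional stopping gives $Q\leq2Q\pi/p+Q/2$. Hence $\pi\geq p/4$.
\end{proof}

\subsection{Idea \#2: Approximations that improve with growth}

\subsubsection{Application to Theorem~\ref{thm growth}}

Suppose that the lattice is high-dimensional. If the clusters of the points of a set $A$ lived in separate copies of $\Z^d$, then their connections to distant points would be independent. The next lemma controls the effect of their sharing one lattice by the energy of $A$. The role of the kernel $\br{x}^{4-d}$ in such hitting estimates is studied in \cite{ASS}.

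\begin{lemma}\label{lem many}
Let $R,t\geq1$, let $A\subseteq\Lambda_R$ be nonempty, and let $N$ be the number of open clusters that meet both $A$ and $\Lambda_R^c$. Then $\P(N<t)\leq CtR^2\En(A)$.
\end{lemma}

\begin{proof}
Let $Y=\Lambda_{2R}\setminus\Lambda_R$. Summing over open clusters $\Cl$, define
\[
Z=\sum_{\Cl}|\Cl\cap A|\,|\Cl\cap Y|\qquad\text{and}\qquad W=\sum_{\Cl}|\Cl\cap A|^2|\Cl\cap Y|^2.
\]
By \eqref{eq tau}, $m:=\E Z\geq c|A|R^2$. Connections in different clusters occur disjointly, so the BK inequality gives $\E Z^2\leq m^2+\E W$. By the Cauchy--Schwarz inequality, $Z^2\leq NW$. Hence $N\geq t$ whenever $Z\geq m/2$ and $W\leq m^2/(4t)$. The inequalities of Chebyshev and Markov give
\[
\P(N<t)\leq8t\,\E W/m^2.
\]

It remains to show that $\E W\leq CR^6|A|^2\En(A)$. Let $g(u)=\sum_{y\in Y}\tau(u,y)$. By \eqref{eq tau}, we have $g(u)\leq CR^2(1+|u|/R)^{2-d}$, so $g\leq CR^2$ and $\sum_vg(v)^2\leq CR^{d+4}$. Treating $|u-v|\leq R$ and $|u-v|>R$ separately, we find that $\sum_v\tau(u,v)g(v)^2\leq CR^6$ for every $u$.

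Fix $x,x'\in A$, apply \eqref{eq tree} to $x,x',y,y'$, and sum over $y,y'\in Y$. By \eqref{eq conv}, the term that pairs $x$ with $x'$ contributes at most $CR^6\br{x-x'}^{4-d}$. Each of the other two terms contributes
\[
\sum_{u,v}\tau(x,u)g(u)\tau(u,v)g(v)\tau(v,x')\leq CR^4\br{x-x'}^{6-d}\leq CR^6\br{x-x'}^{4-d}.
\]
Summing over $x$ and $x'$ completes the proof.
\end{proof}

In our application, $A$ lies in a set $S$ whose edges have already been examined. We therefore apply the lemma in a fresh copy of the lattice, and transfer the conclusion through the edges of $\partial S$. Counting such edges before sprinkling is a familiar device in supercritical percolation; see, e.g., \cite{DERST}.

\begin{proposition}[One-step comparison]\label{prop step}
Let $R,t\geq1$ and $\emptyset\neq A\subseteq S\subseteq\Lambda_R$. Consider critical percolation on the edges that do not touch $S$. Suppose that each edge of $\partial S$ is usable with probability at least $\delta$, independently of the others and of the percolation. Then, except with probability
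\[
CtR^2\En(A)+e^{-\delta t},
\]
the outer endpoint of some usable edge is joined to $\Lambda_R^c$ by an open path that avoids $S$.
\end{proposition}

\begin{proof}
Call an edge of $\partial S$ an {\em exit} if its outer endpoint is joined to $\Lambda_R^c$ by an open path that avoids $S$. Extend the percolation to the whole lattice by sampling new, independent states for the edges that touch $S$.

Each cluster of the extension that meets both $A$ and $\Lambda_R^c$ contains an exit: take the last edge of $\partial S$ on an open path between these sets. Different clusters contain different exits. By Lemma~\ref{lem many}, there are at least $t$ exits, except with probability $CtR^2\En(A)$. Given a set of at least $t$ exits, the probability that none is usable is at most $e^{-\delta t}$.
\end{proof}

\subsubsection{Application to Theorem~\ref{thm all}}

We return to the setting of Section~\ref{sec idea1}. Lemma~\ref{lem round} makes $Q_\delta$ grow for a fixed $\delta$, but we need to lower $\delta$ after every round. To do so, we approximate $Q_\delta$ by $\Psi$, which does not involve $\delta$. The following bound is the same for all states, so the relative error shrinks as $\Psi/M$ grows.

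\begin{proposition}[Averaging over cheap edges]\label{prop average}
For every deterministic state $(S,D)$ and every $\delta\in(0,1-p]$,
\[
\E\Big[\Big(\sqrt{Q_\delta(S,D)}-\sqrt{\Psi(S,D)}\Big)^2\Big]\leq\frac{2M}{\delta^2}.
\]
\end{proposition}

The proof is the revealment argument of Schramm and Steif \cite{SS}. We repeat it because our function also depends on $\Gamma$.

\begin{proof}
Write $f$, $Q$, and $\Psi$ without their arguments. For $e\notin D$, let $\chi_e=(\1_{\{e\text{ open}\}}-p)/\sqrt{p(1-p)}$. For a finite set $I$ of such edges, let $\chi_I=\prod_{e\in I}\chi_e$ and $\hat f(I)=\E[f\chi_I]$. We claim that
\begin{equation}\label{eq level}
\sum_{|I|=k}\hat f(I)^2\leq2kM\Psi\qquad\text{for every $k\geq1$}.
\end{equation}

Let $V$ be the set of vertices joined to $\Gamma$ by open paths with no edge in $D$, and let $\mathcal R$ be the set of edges outside $D$ that touch $V$. Let $\mathcal H$ be generated by $\Gamma$, $V$, and the states of the edges of $\mathcal R$. Then $f$ is $\mathcal H$-measurable, and $\P(e\in\mathcal R)\leq2M$ for each $e$. Changing the states of edges that do not touch $V$ leaves $V$ unchanged. Hence, given $\mathcal H$, the edges outside $D\cup\mathcal R$ are independently open with probability $p$.

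Let $\varphi=\sum\hat f(I)\chi_I$, where the sum runs over any finite collection of sets of size $k$. Given $\mathcal H$, this is a polynomial in the variables $\chi_e$ with $e\notin\mathcal R$. Its constant term is $\E[\varphi\mid\mathcal H]$. Each $I$ that is disjoint from $\mathcal R$ keeps its coefficient, since the other terms drop in degree. By Parseval's identity,
\[
\E[\varphi^2\mid\mathcal H]\geq\E[\varphi\mid\mathcal H]^2+\sum\hat f(I)^2\1_{\{I\cap\mathcal R=\emptyset\}}.
\]
Taking expectations gives $\E\big[\E[\varphi\mid\mathcal H]^2\big]\leq2kM\,\E\varphi^2$. Consequently,
\[
\E\varphi^2=\E[f\varphi]=\E\big[f\,\E[\varphi\mid\mathcal H]\big]\leq\big(2kM\Psi\,\E\varphi^2\big)^{1/2},
\]
which proves \eqref{eq level}.

The variables $\E[\chi_e\mid\eta_\delta]$ are independent and centered, with variance
\[
\rho=\frac{p(1-p-\delta)}{(p+\delta)(1-p)}\leq1-\delta.
\]
Therefore
\[
\Var Q=\sum_{I\neq\emptyset}\rho^{|I|}\hat f(I)^2\leq2M\Psi\sum_{k\geq1}k\rho^k\leq\frac{2M\Psi}{\delta^2}.
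\]
The result follows because $\E Q=\Psi$ and $(\sqrt Q-\sqrt\Psi)^2\leq(Q-\Psi)^2/\Psi$.
\end{proof}

\section{Confinement}\label{sec confine}

This section proves Theorem~\ref{thm confine}. Each $B_j$ is a.s.\ finite by \eqref{eq vol}. A path to $B_{j+1}\setminus B_j$ with at most $j+1$ closed edges has used all of them by the time it first leaves $B_j$. Considering its last exit from $B_j$, we see that $B_{j+1}\setminus B_j$ is covered by the open clusters, in the complement of $B_j$, of the outer endpoints of $\partial B_j$. We bound the volume of these clusters when $d\geq8$ and their radius when $d=7$.

\subsection{The case $d\geq8$}

The event $\{B_j=B\}$ depends only on the edges that touch $B$. Hence, given $B_j$, the size of each of the at most $\Delta|B_j|$ clusters above is stochastically dominated by $|\Cl(0)|$. By Markov's inequality and \eqref{eq vol},
\[
\P\big(|B_{j+1}\setminus B_j|\geq v\bigm|B_j\big)\leq\frac{\Delta|B_j|}{v}\,\E\min\{|\Cl(0)|,v\}\leq C|B_j|v^{-1/2}.
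\]
Take $v=e^j|B_j|^2$. By the Borel--Cantelli lemma, a.s.,
\[
\log|B_{j+1}|\leq2\log|B_j|+j+1
\]
for all large $j$. It follows that $2^{-j}\log|B_j|$ is a.s.\ bounded. The set $B_j$ is connected and contains the origin, so it lies in $\Lambda_{L|B_j|}$. This proves the theorem when $\lambda=2$.

\subsection{The case $d=7$}

Let $r\geq3$ and $R\geq4r$. If $2r$ is regular and $\Lambda_r\conn\Lambda_R^c$, then at least $cr^4(\log r)^{-8}$ vertices of $\Lambda_{2r}$ are joined to $\Lambda_R^c$. By \eqref{eq arm}, the expected number of such vertices is at most $Cr^7R^{-2}$. Markov's inequality and Lemma~\ref{lem regular} give
\begin{equation}\label{eq annulus}
\P(\Lambda_r\conn\Lambda_R^c)\leq Cr^3R^{-2}(\log r)^8+C\exp(-c(\log r)^2).
\end{equation}
Let $R_j=\exp(\lambda^j(2-1/j))$. Since $2\lambda=3$,
\[
R_j^3R_{j+1}^{-2}=\exp\Big(-\frac{2\lambda^{j+1}}{j(j+1)}\Big).
\]
The bound \eqref{eq annulus}, with $r=2R_j$ and $R=R_{j+1}$, is therefore summable in $j$.

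Hence there is a.s.\ an integer $k$ such that $R_k\geq L$, $B_0\subseteq\Lambda_{R_k}$, and no open path joins $\Lambda_{2R_j}$ to $\Lambda_{R_{j+1}}^c$ for any $j\geq k$. By induction, $B_i\subseteq\Lambda_{R_{k+i}}$ for every $i\geq0$. The theorem follows with $K=2\lambda^k$.\qed

\section{Doubly exponential growth}\label{sec growth}

\subsection{The exploration}

Recall that $\delta_j=\exp(-\lambda^j/j^2)$, and define
\[
r_j:=\exp\big(\lambda^j(1+1/j)\big)\qquad\text{and}\qquad I_j:=(p_c+\delta_{j+1},p_c+\delta_j].
\]
The radii grow slightly more slowly than the heuristic allows. Specifically, for $j\geq2$,
\begin{equation}\label{eq slack}
r_{j+1}^2r_j^{-2\lambda}=\exp\Big(-\frac{2\lambda^{j+1}}{j(j+1)}\Big)\leq\delta_j^2.
\end{equation}
Fix a deterministic $j_0$, so large that $\delta_{j+1}\leq\delta_j/2<\frac14$ and $r_j+L\leq r_{j+1}/2$ for all $j\geq j_0$.

Let $S_{j_0}=\Lambda_{r_{j_0}}$. Given $S_j\subseteq\Lambda_{r_j}$, call an edge of $\partial S_j$ {\em usable at step $j$} if it is open or its label belongs to $I_j$. Form $S_{j+1}$ by adding to $S_j$ the sets $\Cl_{r_{j+1}}(y)$, for all outer endpoints $y$ of such edges. With $K=\max_{x\in S_{j_0}}T(0,x)$, we have
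\begin{equation}\label{eq cost}
\max_{x\in S_J}T(0,x)\leq K+\sum_{j_0\leq j<J}w(\delta_j)\qquad\text{for every $J\geq j_0$}.
\end{equation}

Let $\mathcal F_j$ record the sets $S_{j_0},\dots,S_j$, which of the edges touching $S_j$ are open, and which edges were usable at each step before $j$.

\begin{lemma}\label{lem fresh}
Given $\mathcal F_j$, the labels are independent, the labels of the edges that do not touch $S_j$ are uniform, and each edge of $\partial S_j$ is usable at step $j$ with probability at least $\delta_j/2$.
\end{lemma}

\begin{proof}
The set $S_{i+1}$ is determined by $S_i$, the edges usable at step $i$, and the states of the edges touching $S_{i+1}$. Each atom of $\mathcal F_j$ is therefore a product event in the labels of the edges touching $S_j$. This proves the first two claims.

An open edge of $\partial S_j$ is usable. A closed edge of $\partial S_j$ was not usable at an earlier step, since otherwise both of its endpoints would belong to $S_j$. Its label is thus conditionally uniform on the set obtained from $(p_c,1)$ by removing some of the intervals $I_i$ with $i<j$. This set contains $I_j$, which has length at least $\delta_j/2$.
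\end{proof}

\subsection{Proof of Theorem~\ref{thm growth}}

Define the $\mathcal F_j$-measurable event
\[
\Spread_j:=\big\{\En(A)\leq r_j^{-2\lambda}(\log r_j)^{12}\text{ for some nonempty }A\subseteq S_j\big\}.
\]
If $j_0$ is large, then $\Spread_{j_0}$ holds, because $\En(\Lambda_r)\leq Cr^{4-d}\leq Cr^{-2\lambda}$.

Condition on $\mathcal F_j$ and suppose that $\Spread_j$ occurs. By Lemma~\ref{lem fresh}, we can apply Proposition~\ref{prop step} with $S=S_j$, $R=r_{j+1}$, $\delta=\delta_j/2$, and $t=\delta_j^{-3/2}$. When its conclusion holds, some usable edge has an outer endpoint $y\in\Lambda_{r_{j+1}/2}$ with $y\conn\Lambda_{r_{j+1}}^c$. If $r_{j+1}$ is also regular, then the set $\Cl_{r_{j+1}}(y)\subseteq S_{j+1}$ shows that $\Spread_{j+1}$ occurs. By \eqref{eq slack} and Lemma~\ref{lem regular},
\[
\P(\Spread_j\setminus\Spread_{j+1})\leq C\delta_j^{1/2}\lambda^{12j}+\exp\big(-\tfrac12\delta_j^{-1/2}\big)+C\exp(-c\lambda^{2j}).
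\]
The right side is summable and does not depend on $j_0$. Hence the probability that $\Spread_J$ occurs for every $J\geq j_0$ tends to one as $j_0\to\infty$.

When $\Spread_J$ occurs and $J$ is large, the bound $\En(A)\geq1/|A|$ gives
\[
|S_J|\geq r_J^{2\lambda}(\log r_J)^{-12}\geq\exp(\lambda^J).
\]
In view of \eqref{eq cost}, the conclusion of the theorem holds a.s.\ for some $j_0$.\qed

\section{Exponential growth in every dimension}\label{sec all}

\subsection{Growth of the explored set}

Let $p=p_c$, assume that all open clusters are a.s.\ finite, and put $\alpha=(p\log2)/64$. Fix $j_0$ so large that $\sum_{j\geq j_0}2e^{-2\alpha j}\leq\frac14$. In particular, $\alpha j_0>1$. In this section, we define
\[
\delta_j:=\begin{cases}1-p&0\leq j<j_0,\\ e^{-\alpha j}&j\geq j_0,\end{cases}
\]
which is a nonincreasing sequence. Start from $(S_0,D_0)=(\{0\},\emptyset)$, and obtain $(S_{j+1},D_{j+1})$ from $(S_j,D_j)$ by a $\delta_j$-round, which we call round $j$.

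\begin{proposition}\label{prop exp}
With probability at least $1-Ce^{-cj_0}$, we have $|S_j|\geq\frac12e^{8\alpha j}$ for every $j\geq j_0$.
\end{proposition}

\begin{proof}
Fix $h\in(0,1)$. The exploration does not depend on $h$, but the following quantities do:
\[
X_j=\sqrt{\frac{\Psi(S_j,D_j)}{M}},\qquad Y_j=\sqrt{\frac{Q_{\delta_j}(S_j,D_j)}{M}},\qquad Y_j'=\sqrt{\frac{Q_{\delta_j}(S_{j+1},D_{j+1})}{M}}.
\]
We have $X_0=1$. For $j<j_0$, every edge is $\delta_j$-cheap, so $Y_j=X_j$ and $Y_j'=X_{j+1}$.

Let $\mathcal F_j$ record the edges and labels revealed before round $j$. Given $\mathcal F_j$, the labels outside $D_j$ are independent and uniform. We apply Proposition~\ref{prop average} with $\delta=\delta_j$, first conditionally on $\mathcal F_j$ and then conditionally on $\mathcal F_{j+1}$. By Markov's inequality, for each $j\geq j_0$, the bounds
\begin{equation}\label{eq errors}
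|Y_j-X_j|\leq e^{2\alpha j}\qquad\text{and}\qquad|Y_j'-X_{j+1}|\leq e^{2\alpha j}
\end{equation}
hold except with probability $4e^{-2\alpha j}$.

Call round $j$ {\em good} if $Y_j'\geq\sqrt2\,Y_j$ or $|S_{j+1}|\geq MY_j^2/(2h)$. Let $\mathcal G_j$ be generated by $\mathcal F_j$ and $\eta_{\delta_0},\dots,\eta_{\delta_j}$. Whether round $j$ is good is determined by $\mathcal G_{j+1}$. By Lemma~\ref{lem round}, its conditional probability of being good, given $\mathcal G_j$, is at least $p/4$. The number $\nu_j$ of good rounds before round $j$ therefore dominates a binomial variable with parameters $j$ and $p/4$. Except with probability $e^{-pj/32}$, we have $\nu_j\geq pj/8$, that is,
\begin{equation}\label{eq good}
2^{\nu_j/2}\geq e^{4\alpha j}.
\end{equation}
With probability at least $1-Ce^{-cj_0}$, uniformly in $h$, both \eqref{eq errors} and \eqref{eq good} hold for all $j\geq j_0$. Assume that they do.

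Let $Z_j=2^{-\nu_j/2}X_j$ and $\eps_j=e^{-2\alpha j}\1_{\{j\geq j_0\}}$. For every $j\geq0$, both differences in \eqref{eq errors} are at most $2^{\nu_j/2}\eps_j$. We claim that
\begin{equation}\label{eq induct}
|S_j|<\frac{M}{8h}\quad\Longrightarrow\quad Z_j\geq1-2\sum_{i<j}\eps_i\geq\frac34.
\end{equation}
This holds for $j=0$. Suppose that it holds for $j$ and that $|S_{j+1}|<M/(8h)$. Since $S_j\subseteq S_{j+1}$, we have
\[
Y_j\geq2^{\nu_j/2}(Z_j-\eps_j)\geq\tfrac12.
\]
Thus round $j$ can be good only if $Y_j'\geq\sqrt2\,Y_j$. As $Y_j'\geq Y_j$ in any case, we obtain
\[
X_{j+1}\geq Y_j'-2^{\nu_j/2}\eps_j\geq2^{\nu_{j+1}/2}(Z_j-\eps_j)-2^{\nu_j/2}\eps_j.
\]
Hence $Z_{j+1}\geq Z_j-2\eps_j$, which proves \eqref{eq induct}.

By \eqref{eq psi vol}, $|S_j|\geq X_j^2=2^{\nu_j}Z_j^2$. Combining this with \eqref{eq good} and \eqref{eq induct}, we conclude that
\[
\P\Big(|S_j|\geq\min\Big\{\frac{M}{8h},\frac12e^{8\alpha j}\Big\}\text{ for every }j\geq j_0\Big)\geq1-Ce^{-cj_0}.
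\]
Finally, as $h\downarrow0$, the ratio $M/h=\E[1-(1-h)^{|\Cl(0)|}]/h$ increases to $\E|\Cl(0)|$, which is infinite by \eqref{eq shell}. The events in the last display therefore decrease to the event in the statement.
\end{proof}

\subsection{Proof of Theorem~\ref{thm all}}

If there were an infinite open cluster, then $T_\infty$ would be finite and there would be nothing to prove. (This case is excluded by the recent preprint \cite{OAI}, but we do not need that result.) By the zero--one law, we may therefore assume that all clusters are a.s.\ finite.

By Proposition~\ref{prop exp}, a.s.\ there is a choice of $j_0$ for which $|S_j|\geq\frac12e^{8\alpha j}$ for every $j\geq j_0$. For $n\geq3$, the set $S_j$ is then too large to fit in $\Lambda_n$ once $j\geq\max\{j_0,C\log n\}$. Hence
\[
T_n\leq\max_{x\in S_{j_0}}T(0,x)+\sum_{j_0\leq j\leq C\log n}w(e^{-\alpha j}).
\]
The first term is finite and does not depend on $n$. In the sum, $w(e^{-\alpha j})\leq w(e^{-k})$ for $k=\lfloor\alpha j\rfloor\geq1$, and each $k$ arises at most $1+1/\alpha$ times. Since $w(e^{-k})$ is nonincreasing in $k$, the sum is at most $C\sum_{1\leq k\leq\log n}w(e^{-k})$.\qed

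\section{Poisson domination}\label{sec poisson}

For Bernoulli weights, we can account exactly for the gain in each round. We do so with a function of a martingale and an upper bound on its running maximum, in the manner of Az\'ema and Yor \cite{AY}.

\begin{proof}[Proof of Theorem~\ref{thm poisson}]
Call the edges of weight zero open. By exhausting the graph with finite subgraphs, we may assume that it is finite. Fix $B$ and write $q(A)=\P(A\conn B)$. For $q\in(0,1]$, let
\[
G_k(q)=q\sum_{i=0}^k\frac{(\log(1/q))^i}{i!}.
\]
We prove by induction on $k$ that $\P(T(A,B)\leq k)\geq G_k(q(A))$ for every $A$ with $q(A)>0$. For $k=0$, this is an equality.

Let $k\geq1$. Since $G_k'(q)=(\log(1/q))^k/k!$, the function $G_k$ is concave. Its tangent line at $H$ is
\[
\ell(H,Q):=G_k(H)+G_k'(H)(Q-H)=G_{k-1}(H)+Q\,G_k'(H).
\]
This is affine in $Q$ and, by concavity, nondecreasing in $H$ for $H\geq Q$.

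Run phase (i) of a round from $(A,\emptyset)$. Let $Q_u$ be the conditional probability of $\{A\conn B\}$ given the states of the first $u$ revealed edges. Let $A_u$ consist of $A$ and all endpoints of these edges, and let $H_u=q(A_u)$. The event $\{A_u\conn B\}$ does not depend on edges with both endpoints in $A_u$, so $Q_u\leq H_u$.

Moreover, $H_{u+1}\geq H_u$, and $H_{u+1}$ is known after $u$ steps, because it does not depend on the state of the next edge. Since $(Q_u)$ is a martingale, the conditional mean of $\ell(H_{u+1},Q_{u+1})$ after $u$ steps is $\ell(H_{u+1},Q_u)\geq\ell(H_u,Q_u)$. If $\sigma$ is the last step, then
\[
\E\,\ell(H_\sigma,Q_\sigma)\geq\ell(H_0,Q_0)=G_k(q(A)).
\]

It remains to check that $\ell(H_\sigma,Q_\sigma)$ is at most the conditional probability of $\{T(A,B)\leq k\}$ at time $\sigma$. At this time, the clusters of $A$ are fully explored, so $Q_\sigma\in\{0,1\}$.
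\begin{itemize}
\item If $Q_\sigma=1$, then $H_\sigma=1$ and $T(A,B)=0$, so both quantities equal one.
\item If $Q_\sigma=0$, then $\ell(H_\sigma,Q_\sigma)=G_{k-1}(q(A_\sigma))$. We have $T(A,B)\leq1+T(A_\sigma,B)$, and $T(A_\sigma,B)$ does not depend on the revealed edges. The induction hypothesis, applied to $A_\sigma$, gives the required bound.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor log}]
By \eqref{eq shell}, for each $n\geq1$ there is $y$ with $n<|y|\leq n+L$ and $\tau(0,y)\geq cn^{1-d}$. Hence $\P(T_n=0)\geq cn^{1-d}$, and Theorem~\ref{thm poisson} gives the first bound.

For the second, we use a standard reflection argument (see \cite{Cer}). Let $e_1$ be the first coordinate vector. By symmetry, we may take the first coordinate of $y$ to be $|y|$. Reflection in the hyperplane through $y$ orthogonal to $e_1$ and the FKG inequality give $\tau(0,2|y|e_1)\geq\tau(0,y)^2$. Adding a bounded number of open edges, we find that $\tau(0,me_1)\geq cm^{-2(d-1)}$ for every $m\geq1$. Applying the FKG inequality once for each coordinate gives $\tau(0,x)\geq c\br{x}^{-2d(d-1)}$, and Theorem~\ref{thm poisson} completes the proof.
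\end{proof}

\begin{thebibliography}{DERST26}

\bibitem[Aiz97]{Aiz} M. Aizenman. On the number of incipient spanning clusters. {\em Nuclear Phys. B} 485, 1997.

\bibitem[AN84]{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. {\em J. Stat. Phys.} 36, 1984.

\bibitem[ASS25]{ASS} A. Asselah, B. Schapira, and P. Sousi. Capacity in high dimensional percolation. Preprint, 2025.

\bibitem[ADH17]{ADH} A. Auffinger, M. Damron, and J. Hanson. {\em 50 Years of First-Passage Percolation}. University Lecture Series 68, AMS, 2017.

\bibitem[AY79]{AY} J. Az\'ema and M. Yor. Une solution simple au probl\`eme de Skorokhod. In {\em S\'eminaire de Probabilit\'es XIII}, Springer, 1979.

\bibitem[BA91]{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. {\em Ann. Probab.} 19, 1991.

\bibitem[BDH24]{BDH} S. Bhamidi, R. Durrett, and X. Huang. Critical first passage percolation on random graphs. Preprint, 2024.

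\bibitem[Bra78]{Bra} M. D. Bramson. Minimal displacement of branching random walk. {\em Z. Wahrsch. Verw. Gebiete} 45, 1978.

\bibitem[Cal23a]{Cal} J. Calvert. Critical numerosity in collective behavior. arXiv:2302.01919, 2023.

\bibitem[Cal23b]{CalHAT} J. Calvert. Existence of a phase transition in harmonic activation and transport. {\em Electron. J. Probab.} 28, 2023.

\bibitem[Cer15]{Cer} R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. {\em Ann. Probab.} 43, 2015.

\bibitem[CHS23]{CHS} S. Chatterjee, J. Hanson, and P. Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. {\em Comm. Math. Phys.} 403, 2023.

\bibitem[CCD86]{CCD} J. T. Chayes, L. Chayes, and R. Durrett. Critical behavior of the two-dimensional first passage time. {\em J. Stat. Phys.} 45, 1986.

\bibitem[Cha91]{Cha} L. Chayes. On the critical behavior of the first passage time in $d\geq3$. {\em Helv. Phys. Acta} 64, 1991.

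\bibitem[DLW17]{DLW} M. Damron, W.-K. Lam, and X. Wang. Asymptotics for 2D critical first passage percolation. {\em Ann. Probab.} 45, 2017.

\bibitem[DERST26]{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, and V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

\bibitem[DT16]{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. {\em Comm. Math. Phys.} 343, 2016.

\bibitem[FH17]{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. {\em Electron. J. Probab.} 22, 2017.

\bibitem[Gri99]{Gri} G. Grimmett. {\em Percolation}. Second edition, Springer, 1999.

\bibitem[GP97]{GP} G. Grimmett and M. S. T. Piza. Decay of correlations in random-cluster models. {\em Comm. Math. Phys.} 189, 1997.

\bibitem[Har08]{Har} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. {\em Ann. Probab.} 36, 2008.

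\bibitem[HHS03]{HHS} T. Hara, R. van der Hofstad, and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. {\em Ann. Probab.} 31, 2003.

\bibitem[HS90]{HS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. {\em Comm. Math. Phys.} 128, 1990.

\bibitem[HMS23]{HMS} T. Hutchcroft, E. Michta, and G. Slade. High-dimensional near-critical percolation and the torus plateau. {\em Ann. Probab.} 51, 2023.

\bibitem[Kes86]{Kes86} H. Kesten. Aspects of first passage percolation. In {\em Lecture Notes in Math.} 1180, Springer, 1986.

\bibitem[Kes93]{Kes93} H. Kesten. On the speed of convergence in first-passage percolation. {\em Ann. Appl. Probab.} 3, 1993.

\bibitem[KZ97]{KZ} H. Kesten and Y. Zhang. A central limit theorem for ``critical'' first-passage percolation in two dimensions. {\em Probab. Theory Related Fields} 107, 1997.

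\bibitem[KN11]{KN} G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. {\em J. Amer. Math. Soc.} 24, 2011.

\bibitem[Ope26]{OAI} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

\bibitem[SS10]{SS} O. Schramm and J. E. Steif. Quantitative noise sensitivity and exceptional times for percolation. {\em Ann. of Math.} 171, 2010.

\bibitem[Zha99]{Zha} Y. Zhang. Double behavior of critical first-passage percolation. In {\em Perplexing Problems in Probability}, Birkh\"auser, 1999.

\end{thebibliography}

\end{document}
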